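\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Chaotic directions of every surface]{The Novikov--Maltsev conjecture for every smooth triply periodic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Arnoux-Rauzy interval exchanges describe the chaotic plane sections of one triply periodic polyhedron, and their set of parameters, the Rauzy gasket, has Hausdorff dimension smaller than two. Novikov and Maltsev conjectured the same bound for the chaotic directions of any given triply periodic surface. We prove it for every smooth surface, in any genus, without genericity or symmetry assumption; the bound depends only on the genus. In particular, for each such surface and almost every direction, every component of every plane section lies in a strip.
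\end{abstract}
\maketitle

{\em Novikov's problem} \cite{nov} asks for the behaviour of the curves cut on a triply periodic surface by the planes orthogonal to a direction $H$. These are the trajectories of electrons on a Fermi surface in a magnetic field. By the work of Zorich \cite{zor} and Dynnikov \cite{dyn}, an unbounded section usually stays in a strip, and its projection to the $3$-torus fills a surface of genus one. The directions for which this fails are called {\em chaotic}; see the surveys \cite{dl} and \cite{dmn}. They give minimal interval exchanges whose translation lengths span a rational space of dimension at most three, so that the theory of typical interval exchanges does not apply to them.

The best understood examples are the Arnoux-Rauzy interval exchanges \cite{ar}, whose ergodic properties are studied by Arnoux, Cassaigne, Ferenczi and Hubert in \cite{acfh}. They come from the regular skew polyhedron $\{4,6\,|\,4\}$, whose chaotic directions are described by the {\em Rauzy gasket} \cite{dd} \cite{dhs}. Avila, Hubert and Skripchenko \cite{ahs1} proved that this set has Hausdorff dimension smaller than two. This is one case of a conjecture of Novikov and Maltsev \cite{mn}, which we take in the form stated in \cite[Section 2.1]{ahs2} and \cite[Section 4.1]{pr}: {\em for every surface, the chaotic directions form a set of Hausdorff dimension smaller than two}. A theorem of Dynnikov, Hubert, Mercat, Paris-Romaskevich and Skripchenko, announced in \cite{pr}, states that chaotic regimes have measure zero in the family of centrally symmetric surfaces of genus three. Both results rest on an explicit renormalization algorithm, special to the family.

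A statement on typical members of a family says nothing about a given surface, and the surfaces with the richest diagrams are not typical. Indeed, chaos requires a condition of codimension one on the pair made of the surface and the direction \cite{dyn}, and a symmetry exchanging the two sides of the surface can make this condition automatic. Our main result holds for each individual surface, as the theorem of Kerckhoff, Masur and Smillie \cite{kms} does for translation surfaces.

\begin{theorem}\label{main} For every $g$ there exists $\eta(g)>0$ such that, for every smooth triply periodic surface of genus at most $g$, the set of chaotic directions has Hausdorff dimension at most $2-\eta(g)$. \end{theorem}

To our knowledge, even the following consequence was not known for an arbitrary surface of genus three.

\begin{corollary}\label{c1} For every smooth triply periodic surface and Lebesgue almost every direction, each component of each plane section lies in a strip of finite width. \end{corollary}

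This applies for example to the minimal surfaces P and D of Schwarz and to the gyroid. For functions with a symmetry which reverses the sign, we can treat all the levels together. This covers the tight-binding dispersion law $\cos y_1+\cos y_2+\cos y_3$, the standard smooth example of the theory, see \cite{dl} \cite{mal}.

\begin{corollary}\label{c2} Let $F$ be smooth and triply periodic, with $0$ as a regular value. Suppose that $F(y_0+y)=-F(y)$ for all $y$, or that $F(y_0-y)=-F(y)$ for all $y$. Then, outside a set of directions of Hausdorff dimension smaller than two, every curve contained in a plane section of any level of $F$ lies in a strip. \end{corollary}

The proof uses no explicit algorithm. We look at the words of the interval exchange whose cylinders have length at least $\delta$, as in Boshernitzan's approach to unique ergodicity \cite{bos}, and at the growth of their displacements in $\Z^3$ when $\delta$ decreases. Because the surface is embedded, most of this growth takes place at scales where the system has bounded complexity in a suitable basis of $\Z^3$ (Proposition \ref{frame}). At such a scale, either there is a gap in the chaotic set nearby, or two saddles are in resonance (Proposition \ref{hole}). Finally, frequent resonances are exponentially unlikely (Proposition \ref{reso}); this last step is in the spirit of the non-divergence estimates of Kleinbock and Margulis \cite{km}.

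\section{Basic definitions}

\begin{definition} A {\em smooth triply periodic surface} is a set $\hat M=F^{-1}(0)$, where $F:\R^3\to\R$ is $C^\infty$ and $\Z^3$-periodic, and $0$ is a regular value. Its {\em genus} is the largest genus of a component of $M=\hat M/\Z^3$. \end{definition}

Other lattices reduce to $\Z^3$ by a linear map. Up to a permutation of the coordinates, we write directions as $H=(H_1,H_2,1)$ with $|H_1|,|H_2|\le1$. The {\em height} of $y\in\R^3$ is $H\cdot y$, and we put $\pr(y)=(y_1,y_2)$. The level lines of the height define a foliation of $\hat M$ and of $M$, singular at the {\em tangency points}. We orient each leaf so that, in its plane, the set $\{F<0\}$ is on its left.

\begin{definition} A direction is {\em chaotic} if the closure of some leaf in $M$ is a subsurface of genus at least two, or if some component of a plane section of $\hat M$ is contained in no strip. It is {\em regular} if all the tangency points are non-degenerate critical points of the height. \end{definition}

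Thus we include both of the usual meanings of the word chaotic.

\begin{definition} Words and subwords are finite and nonempty. A word is {\em primitive} if it is not a power of a shorter one. A dyadic interval has {\em generation} $i$ if its length is $2^{-i}$. A finite sequence of real numbers is {\em $\rho$-separated} if any two of its terms differ by at least $\rho$. \end{definition}

\section{Plane sections and interval exchanges}

\subsection{Diophantine directions}

\begin{definition} A regular direction is {\em diophantine} if there is $c>0$ such that
\begin{equation}\label{dio} |H\cdot z|\ge c\,\big((1+|z_1|)(1+|z_2|)\big)^{-11/10} \end{equation}
whenever $z\neq0$ is in $\Z^3$ or is the difference of two tangency points of $\hat M$. \end{definition}

\begin{lemma}\label{ldio} The directions which are not diophantine form a set of Hausdorff dimension at most $41/21$. \end{lemma}
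{\bf Proof}\\
The non-regular directions are the critical values of the Gauss map, and have dimension at most one \cite[3.4.3]{fed}. The others are covered by countably many closed squares, on each of which the tangency points are the $p_i(H)+m$, $m\in\Z^3$, for finitely many smooth maps $p_i$. For $z=p_j-p_i+m\ne0$, the function $H\cdot z$ of $(H_1,H_2)$ has gradient $(z_1,z_2)$, which is not zero where $H\cdot z=0$. So each of these functions vanishes on a set of dimension at most one.

Let $r=|m_1|+|m_2|$ be large, $\Pi=(1+|m_1|)(1+|m_2|)\geq r$ and $\psi=\Pi^{-11/10}$. The set $\{|H\cdot z|\le\psi\}$ is covered by $O(r/\psi)$ discs of radius $\psi/r$, and it is empty except for $O(r)$ values of $m_3$. The series $\sum_{m_1,m_2}r(\psi/r)^{s-1}$ converges for $41/21<s\le2$, and we conclude by the Hausdorff--Cantelli lemma. \qed

\subsection{The interval exchange}\label{siet}

The following reduction is classical, see \cite{zor} \cite{dyn}. Let $H$ be diophantine. The surface $M$ splits into finitely many periodic and minimal components. No separatrix joins two different saddles, and closed leaves and separatrix loops lift to closed curves in $\hat M$. We call a saddle {\em essential} if it has no separatrix loop.

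A minimal component $N$ is bounded by loops. If we cap them with discs, the Poincar\'e--Hopf formula shows that $N$ contains $k=2g(N)-2$ essential saddles. Let $\hat N$ be the preimage of $N$ in $\hat M$. If $k=0$, the image of $\pi_1(N)$ in $\Z^3$ has rank at most two. Each component of $\hat N$ then stays at bounded distance from a rational plane, and its sections lie in strips. Thus {\em a chaotic diophantine direction has a minimal component $N$ with $2\le k\le 2g-2$}.

We fix such an $N$; from now on, ``saddle'' means essential saddle of $\hat N$. The saddles are the points $p_i+m$, $1\le i\le k$, $m\in\Z^3$. The {\em sign} of $p=p_i+m$ is the sign $\sigma(p)=\sigma_i$ of $\nabla F(p)\cdot H$.

We choose a transversal arc $I\subset N$ such that the leaves issued from its two endpoints reach essential saddles without meeting $I$ again. We fix a lift $\hat I$, and parametrize $I$ by the height on $\hat I$. The first return map $T$ is a minimal exchange of $d=2k+1$ intervals $I_a$; the boundary loops of $N$ create no discontinuity. The leaves issued from $I_a\subset\hat I$ arrive on $\hat I+v_a$ for some $v_a\in\Z^3$, and
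$$Tx=x-H\cdot v_a\qquad(x\in I_a).$$
Let $\DD$ be the set of the $d+1$ endpoints of the $I_a$. The leaf issued from $\beta\in\DD$ ends at a saddle $p(\beta)$, and $\beta=H\cdot p(\beta)$.

For a word $w=w_0\dots w_{r-1}$ we put $v(w)=\sum v_{w_j}$. Its {\em width} $\mu(w)$ is the length of the interval $I_w=\bigcap T^{-j}I_{w_j}$. An orbit segment $x_0,\dots,x_r$ with $x_0\in I_w$ {\em reads} $w$, and corresponds to an arc of leaf crossing the lifts $\hat I+v(w_0\dots w_{j-1})$. If $|x_j-\beta|\le\rho$, we say that this crossing {\em passes within $\rho$} of the saddle $p(\beta)+v(w_0\dots w_{j-1})$.

\begin{definition} A {\em class} is a formal difference $z=(p_j+m)-p_i$ of two saddles, seen in the group $\Z^k\oplus\Z^3$; when $i=j$ it is just the vector $m$. We put
$$m(z)=m,\qquad \xi(z)=m_1,\qquad h(z)=H\cdot(p_j+m-p_i),$$
and write $\xi(w)$, $h(w)$ for $\xi(v(w))$, $h(v(w))$. If an orbit segment reads $w$, begins near $\beta\in\DD$ and ends near $\beta'\in\DD$, its class is $p(\beta')+v(w)-p(\beta)$. A {\em $\rho$-link} is an orbit segment between two consecutive visits to the $\rho$-neighbourhood of $\DD$. \end{definition}

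We use the fact that $M$ is embedded through two local properties, which hold for all $\rho$ smaller than some $\rho_0>0$.\\

{\bf (P1)} {\em Let $\Sigma$ be an open interval of length $2\rho$ whose midpoint and endpoints are not critical heights. The saddles with height in $\Sigma$ are the vertices of a locally finite oriented graph $\Gamma_\Sigma$ in the plane, with two incoming and two outgoing edges, alternating, at each vertex. The difference of the ends of an edge is the class of a $\rho$-link. For any non-critical $c\in\Sigma$, the leaves of $\hat N$ at height $c$ correspond to the paths which turn right at $p$ if $\sigma(p)(c-H\cdot p)<0$, and left otherwise.}

To get $\Gamma_\Sigma$, draw the section at the middle height and contract, for each vertex $p$, a short chord between the two strands which pass near $p$. Between two vertices, all the leaves with height in $\Sigma$ read the same word. The rule holds because the critical value near $p$ of $F$, restricted to the plane of height $c$, has the sign of $\sigma(p)(c-H\cdot p)$.\\

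For a point on an arc of leaf issued from a lift of $I$, we call {\em adjacent crossings} the last crossing of a lift of $I$ before it and the next one, if there is one. For a point on a lift of $I$, we take the point itself.\\

{\bf (P2)} {\em If two such points are at distance at most $\rho$ in $\R^3$, they have adjacent crossings which lie on the same lift of $I$, or which pass within $10\rho$ of the same saddle.}

Indeed, the two points are joined in $\hat M$ by a path of length at most $2\rho$. Unless this path meets a lift of $I$, follow their leaves backwards. Apart from turns around boundary loops, they stay together until they reach a lift of $I$, except if they are separated by a saddle or by an endpoint of a lift of $I$. In these cases, the height of that saddle, or of the saddle attached to that endpoint, is within $10\rho$ of theirs.

\subsection{Types and constants}\label{stype}

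The {\em type} of $H$ consists of the following data:
\begin{itemize}
\item a closed dyadic square of regular directions containing $(H_1,H_2)$, with the smooth continuations of $p_1,\dots,p_k$ to this square;
\item the signs $\sigma_i$, the vectors $v_a$, and the saddles $p(\beta)$, written as $p_i+m$ and listed from left to right;
\item an integer $B$ which bounds $1/\rho_0$, the inverse of the constant in \eqref{dio}, $|I|$, the $1/|I_a|$, the $|v_a|$, the integer vectors in the $p(\beta)$, and the $C^1$ norms of the $p_i$.
\end{itemize}
There are countably many types. So, by Lemma \ref{ldio}, Theorem \ref{main} and Corollary \ref{c1} follow from

\begin{theorem}\label{box} For every $k\geq2$ there is $\eta>0$ such that the set $E$ of all directions which admit a given type with $k$ saddles has upper box dimension at most $2-\eta$. \end{theorem}

We now fix a type. It is essential that $\eta$ does not depend on $B$. We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $k$ and on the parameters already introduced, {\em but not on $B$}; we write $O_B$ when dependence on $B$ is allowed. All the parameters are eventually fixed as functions of $k$, with three exceptions which are chosen last: a number $D_*$, large compared with $B$; then a small number $\delta_0$; then an integer $n$, which tends to infinity. All scales $\delta$ are at most $\delta_0$.

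\subsection{Two consequences of planarity}

The first one is a local form of the Euler characteristic count used in \cite{dyn}.

\begin{lemma}\label{charge} Let $S$ be a finite set of vertices of $\Gamma_\Sigma$, and $c<c'$ two non-critical heights in $\Sigma$. Then
$$\Big|\sum_{p\in S,\ c<H\cdot p<c'}\sigma(p)\Big|$$
is at most the number of edges going out of $S$. \end{lemma}
{\bf Proof}\\
Call {\em face} a path, closed or bi-infinite, which always turns left. For the height $c$, form an auxiliary graph whose nodes are the faces meeting $S$. Each $p\in S$ at which the leaves turn right gives an edge between the two faces through $p$. Let $r(c)$ be the number of these edges. Recall that $\hat N$ has no closed leaf.

The auxiliary graph has no cycle. Indeed, by running along the left sides of the faces of a simple cycle and through the corresponding vertices, we would get a Jordan curve which no leaf crosses, with leaves on both sides; a leaf inside would be closed. Moreover, each component of the auxiliary graph contains a face which goes out of $S$, as otherwise its faces would give a finite set of edges which the leaves never quit.

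So $r(c)$, which is the number of nodes minus the number of components, lies between the number of faces contained in $S$ and the number of faces meeting $S$. The same holds for $r(c')$. These two bounds differ at most by the number of edges going out of $S$, and our sum is $r(c)-r(c')$. \qed\\

For the second one, let $f,f'\in\Z^3$ be independent, and let $\zeta,\zeta'$ be paths in $\R^3$ from a point $y$ to $y+f$ and $y+f'$. They give a closed curve $Y=\zeta\cup(\zeta'+f)\cup(\zeta+f')\cup\zeta'$. The {\em filling} of $\pr Y$ is its union with the bounded components of its complement. Let $Y^*$ be the set of points whose projection is in this filling, and whose height is the height of some point of $Y$. We call $W=Y^*+\Z f+\Z f'$ the {\em wall} defined by $\zeta,\zeta'$.

\begin{lemma}\label{wall} The wall $W$ is path-connected, and the function $\det(f,f',\cdot)$ has a minimum and a maximum on $W$. Every path on which this function takes both these values meets $W$. \end{lemma}
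{\bf Proof}\\
The filling is a locally connected plane continuum which does not separate the plane, hence it is contractible, and so is the compact set $Y^*$. The first assertion follows. The loop $Y$ extends to a map from a square to $Y^*$, and then by periodicity to a map $\R^2\to W$ at bounded distance from a linear parametrization of $\R f+\R f'$. Take a subpath between the two extreme values, and extend it by two open rays on which the determinant is outside its range on $W$ and tends to $-\infty$ and $+\infty$. The resulting curve has intersection number $\pm1$ with our map, and the rays miss $W$. \qed

\section{Induction}

For $H\in E$ we define
$$D(\delta)=D_*+\max\{|\xi(w)| : \mu(w)\ge\delta\}.$$

\subsection{Periodic words and separated segments}

If $\mu(u)>0$, then $h(u)\ne0$ by minimality, and
\begin{equation}\label{power} \mu(u^e)=\mu(u)-(e-1)|h(u)| \end{equation}
as long as the right-hand side is positive.

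\begin{lemma}\label{per}
\begin{itemize}
\item[(i)] Suppose $\mu(w)\ge\rho$ and $w$ has a subword $u_0$ with $|h(u_0)|<\rho/10$. Then $w=u^eu'$, where $e\geq1$, $u$ is primitive, $u'$ is empty or a proper prefix of $u$, and $|h(u)|\le|h(u_0)|$.
\item[(ii)] If $u$ is primitive, $\mu(u)\ge\rho$ and $|h(u)|<\rho/8$, every subword of $u^2$ shorter than $u$ has $|h|\ge\rho/8$. Up to cyclic permutation, there are at most $d$ such words $u$.
\item[(iii)] For small $\rho$, if $\mu(w)\ge\rho$ then $D_*+|v(w)|\le\rho^{-4}$.
\end{itemize}\end{lemma}
{\bf Proof}\\
Let $(x_j)$ be the orbit of the midpoint of $I_w$. The open interval of radius $\mu(w)/2$ around $x_j$ lies in $I_{w_j}$ for $j<|w|$, and in $TI_{w_{j-1}}$ for $0<j\leq |w|$. So a return at distance less than $\mu(w)/2$ propagates forwards and backwards: the length of any subword with $|h|<\mu(w)/2$ is a period of $w$. This gives (i). Applied to $u^2$, which has no period smaller than $|u|$, it gives the first part of (ii).

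Now take the point of $I_u$ at distance $\rho/2$ from its right end. It is in $I_{u^2}$, and one of its first $|u|$ iterates is $\beta-\rho/2$, where $\beta$ is the right end of some $I_a$. A cyclic permutation of $u$ is then the word read by $\beta-\rho/2$ until its first return at distance less than $\rho/8$. This proves (ii).

In (iii), either $(x_j)$ is $\rho/10$-separated and $|w|=O_B(\rho^{-1})$, or (i) applies. In the second case $|u|=O_B(\rho^{-1})$ by (ii), and $e=O_B(\rho^{-11/5})$ by \eqref{dio} and \eqref{power}. \qed

\begin{definition} A {\em $(C,\delta)$-segment} is a $\delta/C$-separated orbit segment $x_0,\dots,x_r$ such that $x_0$ and $x_r$ are within $C\delta$ of $\DD$, while $x_0,\dots,x_{r-1}$ are at distance at least $\delta/C$ from $\DD$.

A subset of $\hat N$ is {\em $(C,\delta)$-small} if it is a union of at most $C$ arcs, each of which is a lift of the arc of leaf of a $(C,\delta)$-segment, or of a subinterval of $I$ within $C\delta$ of $\DD$, or of the separatrix from a point of $\DD$ to its saddle. \end{definition}

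\begin{lemma}\label{seg} With constants depending on $C$:
\begin{itemize}
\item[(i)] the word read by a $\delta/C$-separated orbit segment has $|\xi|\lesssim D(\delta)$;
\item[(ii)] the number of classes of $(C,\delta)$-segments is $\lesssim1$;
\item[(iii)] if $Y,Y'$ are $(C,\delta)$-small, the number of $m\in\Z^3$ with $\dist(Y+m,Y')\le C\delta$ is $\lesssim1$.
\end{itemize}\end{lemma}
{\bf Proof}\\
Such a separated segment visits a neighbourhood of $\DD$ of size $\lesssim\delta$ a bounded number of times. Cut it at its visits to the $\delta$-neighbourhood. Each piece, without its first letter, has width at least $\delta$, so each piece contributes at most $D(\delta)$ to $|\xi|$. This gives (i).

For (ii), cover the $C\delta$-neighbourhood of $\DD$ by boundedly many intervals shorter than $\delta/C$. The segments starting in one of them read prefixes of the word of the longest one, and they end at times when the longest one is within $(C+1)\delta$ of $\DD$.

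For (iii) we apply (P2). Suppose two arcs of $Y+m$ and $Y'$ meet the same lift of $I$ at distance $\lesssim\delta$. Their orbits read the same letters until they come within $\lesssim\delta$ of $\DD$, which happens at the latest when one of them ends. So in both cases of (P2), $Y+m$ and $Y'$ pass within $\lesssim\delta$ of a common saddle. Each of $Y$, $Y'$ passes so near boundedly many saddles. \qed

\subsection{Steps}\label{ssteps}

Let $C_0=2d+4$, $L=C_0^{100}$, and
$$\delta_t=L^{-t}\delta_0,\qquad D_t=D(\delta_t),\qquad g_t=\log_L(D_{t+1}/D_t)\geq 0.$$
For each $t$ we choose a word $w$ with $\mu(w)\ge\delta_{t+1}$ and $D_{t+1}=D_*+|\xi(w)|$. We use a parameter $A_0\geq L$, large in terms of $L$, which is fixed in Proposition \ref{jump}. Then we take an integer $l_0\ge400\,d\log_LA_0$, and put $A_1=10L^{l_0}$.

\begin{definition} The step $t$ is {\em slow} if $D_{t+1}\le C_0D_t$, and is a {\em jump} if $D_{t+1}\ge A_0D_t$. Any other step is {\em twisted} if $w$ has a subword with $|h|<\delta_{t+1}/A_1$, and {\em straight} otherwise. \end{definition}

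\begin{lemma}\label{steps}
\begin{itemize}
\item[(i)] At a jump, there are a primitive word $u$ and $e\ge1$ such that $\mu(u^e)\ge\delta_{t+1}$, $|h(u)|<\delta_{t+1}/10$, $|h(u^e)|\le3\delta_t$ and $|\xi(u^e)|\ge D_{t+1}/2$. All the subwords of $u$ have $|\xi|\lesssim D_t$, with a constant independent of $A_0$.
\item[(ii)] Among $l_0$ consecutive steps, at most $2d$ are twisted.
\item[(iii)] At a straight step, there are $\beta_t\in\DD$ and a $(2A_1L,\delta_t)$-segment with both ends within $\delta_t$ of $\beta_t$, whose class $f_t\in\Z^3$ satisfies
$$D_t\le|\xi(f_t)|\le D_{t+1},\qquad \delta_{t+1}/A_1\le|h(f_t)|\le2\delta_t.$$
\end{itemize}\end{lemma}
{\bf Proof}\\
At a jump, Lemma \ref{seg}(i) shows that $w$ has a subword with $|h|<\delta_{t+1}/10$, as $A_0$ is large. So, at a jump or a twisted step, $w=u^eu'$ as in Lemma \ref{per}. We have $\mu(u)<2\delta_t$. Otherwise \eqref{power} would give $\mu(u^{\lceil e/2\rceil})\ge\delta_t$, hence $D_{t+1}\le4D_t$. Thus $|h(u^e)|\le3\delta_t$ by \eqref{power}. By Lemmas \ref{per}(ii) and \ref{seg}(i), the subwords of $u$, including $u'$, have $|\xi|\lesssim D_t$. This gives (i).

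The words $u$ of the twisted steps $t_0\le t<t_0+l_0$ all satisfy the hypothesis of Lemma \ref{per}(ii) with $\rho=\delta_{t_0+l_0}$. They have $\delta_{t+1}\le\mu(u)<2\delta_t$, and a cyclic permutation changes the width by at most $|h(u)|$. So each of the $d$ possible cyclic words serves for at most two steps, whence (ii).

For (iii), take the orbit of the midpoint of $I_w$. Suppose that $|\xi|<D_t$ on every piece between two visits to the $\delta_t$-neighbourhood of the same point of $\DD$. Each time the orbit comes near a point of $\DD$, skip to its last visit near this point. This cuts $w$ into at most $d+1$ such pieces and at most $d+2$ pieces without intermediate visit. Then $D_{t+1}\le(2d+4)D_t$, and the step is slow. So one of the pieces has $|\xi|\ge D_t$, and it has the required properties. \qed\\

We choose integers $l_1$ with $L^{l_1-1}\ge3A_1$, and $l_2\ge200(d+1)l_1\log_LA_0$.

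\begin{definition} A straight step $t$ is {\em active} if there is a straight step $t'$ with $\beta_{t'}=\beta_t$ and $l_1\le t-t'\le l_2$. \end{definition}

Among $l_2$ consecutive steps, at most $(d+1)l_1$ are straight and not active. By our choice of $L$, $l_0$ and $l_2$, for large $n$,
\begin{equation}\label{lazy} \sum\{g_t : t<n,\ t\mbox{ is neither active nor a jump}\}\le 3n/100. \end{equation}
At an active step, $f=f_t$ and $f'=f_{t'}$ are classes of $(K_0,\delta_t)$-segments based near the same point of $\DD$, with $K_0=2A_1L^{l_2+1}$. Both have $|h|\lesssim\delta_t$ and $|\xi|\lesssim D_t$. As $|h(f')|\ge3\delta_t$ and $|\xi(f')|\le D_t$,
\begin{equation}\label{rank} |h(f)\xi(f')-h(f')\xi(f)|\ge\delta_tD_t. \end{equation}

\subsection{Frames}

The next statement replaces the induction matrices of the Arnoux-Rauzy systems.

\begin{proposition}\label{frame} There is a constant $K\ge K_0$ with the following property. Let $t$ be active, $\delta=\delta_t$, $D=D_t$. There are a basis $b_1,b_2,b_3$ of $\Z^3$ and saddles $q_i\in p_i+\Z^3$ such that
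\begin{itemize}
\item[(i)] every word of width at least $K\delta$ has $|h|\ge\delta/K$;
\item[(ii)] $b_1,b_2$ span the same plane as $f,f'$, and each $q_j-q_i$ is a sum, with signs, of at most $k$ classes of $(2K,\delta)$-segments;
\item[(iii)] the $b_l$ and the $q_j-q_i$ have $|h|\lesssim\delta$ and $|\xi|\lesssim D$, and $|h(b_1)\xi(b_2)-h(b_2)\xi(b_1)|\gtrsim\delta D$;
\item[(iv)] if $q_j-q_i+\sum m_lb_l$ is the class of a $(C,\delta)$-segment, the $m_l$ are bounded in terms of $C$.
\end{itemize}\end{proposition}
{\bf Proof}\\
We join the ends of the two segments of $f$ and $f'$ to $\beta_t$ along $I$. This gives paths $\zeta,\zeta'$, hence a small closed curve $Y$ and a wall $W$. Let $Y^{**}$ be $Y^*$ with its interval of heights enlarged by $C'\delta$ on each side. We claim that
\begin{equation}\label{mult} \#\{m\in\Z^3 : (Y^{**}+m)\cap Y^{**}\ne\emptyset\}\lesssim1, \end{equation}
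with a constant depending on $C'$. Indeed, if the fillings of two disjoint plane continua meet, one of the continua lies in a bounded complementary component of the other, and this is impossible for two translates. So $\pr(Y+m)$ meets $\pr Y$. As the heights are close, $\dist(Y+m,Y)\lesssim\delta$, and Lemma \ref{seg}(iii) applies.

If $m\in\Z^3$ is in the plane $\R f+\R f'$, then $W+m$ meets $W$ by Lemma \ref{wall}. By \eqref{mult}, {\em the index of $\Z f+\Z f'$ in the integer lattice of this plane is bounded}.\\

We prove (i). Suppose $\mu(u)\ge K\delta$ and $|h(u)|<\delta/K$, and put $m=v(u)$. In this part of the proof, the constants do not depend on $K$. Let $Z$ be the path which starts from the midpoint $x$ of $I_u$ in $\hat I$, follows the leaf which reads $u$, then goes along $\hat I+m$ to $x+m$. The orbit of $x$ reads $u^2$, and meanwhile stays at distance at least $K\delta/3$ from $\DD$.

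Assume $\det(f,f',m)\ne0$. By Lemma \ref{wall} the curve $Z+\Z m$ meets $W$, so after translating $Y$ we may suppose that $Z$ meets $Y^*$. Let $r$ be the bound in \eqref{mult} for $C'=1$, and let $K>r$. The heights on the connected set $Z'=\bigcup_{j=0}^r(Z+jm)$ vary by at most $\delta$. If $\pr Z'$ were contained in the filling of $\pr Y$, the point $x$ would belong to $r+1$ translates of $Y^{**}$. So $\pr Z'$ meets $\pr Y$, and $\dist(Z',Y)\lesssim\delta$. For large $K$ the second case of (P2) is excluded, so a point of one of the segments of $f,f'$ is within $\lesssim\delta$ of some $T^jx$, $0\le j<|u|$. During $|u|$ steps its orbit follows that of $T^jx$. It stays farther than $K_0\delta$ from $\DD$, so it remains in its segment, and it comes back at distance $|h(u)|<\delta/K_0$. This contradicts the separation.

Thus $m=\lambda f+\lambda'f'$, where $\lambda,\lambda'$ are rational with bounded denominators. By \eqref{power}, $\mu(u^e)\ge\delta$ for $e\le K^2/2$, so $|\xi(m)|\lesssim D/K^2$. With $|h(m)|<\delta/K$ and \eqref{rank}, this gives $|\lambda|,|\lambda'|\lesssim1/K$. For large $K$ we get $m=0$, which contradicts minimality. This proves (i) and fixes $K$.\\

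Let $\rho\ge K\delta$. If we move a $\rho$-link by $\rho/2$, so that its first point goes away from $\DD$, all its points but the last are at distance at least $\rho/2$ from $\DD$. Its word has width at least $\rho$, so by (i)
\begin{equation}\label{link} \mbox{the class of a $\rho$-link is the class of a $(2\rho/\delta,\delta)$-segment.} \end{equation}
By minimality, the $K\delta$-links connect the $k$ essential saddles of $N$. We choose a spanning tree and lift it; this defines the $q_i$. We take for $b_1,b_2$ a basis of the integer lattice of $\R f+\R f'$, with bounded coordinates on $f,f'$. We complete it by $b_3$; by \eqref{rank}, after adding to $b_3$ an integer combination of $f,f'$, we have $|h(b_3)|\lesssim\delta$ and $|\xi(b_3)|\lesssim D$. Now (ii) and (iii) follow from \eqref{link}, Lemma \ref{seg}(i), \eqref{rank} and the bound on the index.\\

For (iv), let $m=\sum m_lb_l$. With two paths of the tree, the segment gives a small path $Z$ from $q_1$ to $q_1+m$, on which the height varies by $\lesssim\delta$. Suppose $\det(f,f',m)\ne0$. The curve $Z+\Z m$ meets every translate of $W$. So each of the $|\det(f,f',m)|$ cosets of $\Z f+\Z f'+\Z m$ contains a vector $m'$ such that $Y^*+m'$ meets $Z$. For such an $m'$, either $\pr Z$ meets $\pr(Y+m')$, and then $\dist(Z,Y+m')\lesssim\delta$; or $\pr Z$ is in the filling, and then $q_1\in Y^{**}+m'$ for a suitable $C'$. By Lemma \ref{seg}(iii) and \eqref{mult}, $|m_3|\le|\det(f,f',m)|\lesssim1$. As $|h(m)|\lesssim\delta$ and $|\xi(m)|\lesssim D$, (iii) bounds $m_1$ and $m_2$. \qed\\

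For an active step $t$ and a class $z=q_j-q_i+\sum m_lb_l$, we put
$$\nu_t(z)=m_3,\qquad \|z\|_t=1+\max_l|m_l|,\qquad |z|_t=\max\big(|h(z)|/\delta_t,\ |\xi(z)|/D_t\big).$$
The function $\nu_t$ is additive, and we extend it linearly. By (iii), $|z|_t\lesssim\|z\|_t$, and for $X\geq1$
\begin{equation}\label{count} \mbox{there are $\lesssim X^2$ classes with $|z|_t\le X$ and a given value of $\nu_t$.} \end{equation}
The vector $\omega=(0,1,-H_2)$ spans the common kernel of $h$ and $\xi$ in $\R^3$. The determinant in (iii) is $|\det(b_1,b_2,\omega)|=|\nu_t(\omega)|$, so this number is comparable to $\delta_tD_t$. We put $\alpha_t(z)=\nu_t(z)/\nu_t(\omega)$.

\begin{lemma}\label{tele} Let $t\le t'$ be active. Then $\delta_{t'}D_{t'}\lesssim\delta_tD_t$. If $|z|_{t'}\le1$, then
$$|\alpha_t(z)-\alpha_{t'}(z)|\lesssim\frac1{\delta_{t'}D_t}\qquad\mbox{and}\qquad |m(z)|=O_B\big(|\alpha_{t'}(z)|+1/\delta_{t'}\big).$$\end{lemma}
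{\bf Proof}\\
A $(2K,\delta_{t'})$-segment, being separated, is a concatenation of $\lesssim\delta_t/\delta_{t'}$ $\rho$-links with $\rho=3K\delta_t$. By \eqref{link} and (iv), its class has $\|\cdot\|_t\lesssim\delta_t/\delta_{t'}$. So this bound holds for the classes $f$, $f'$, $q_j-q_i$ of the step $t'$. As $|\xi(f)|\ge D_{t'}$, we get the first assertion. If $|z|_{t'}\le1$, then by \eqref{rank}
$$z=(q_j-q_i)+\lambda f+\lambda'f'+\alpha_{t'}(z)\,\omega\qquad\mbox{with }|\lambda|,|\lambda'|\lesssim1.$$
We apply $\alpha_t$ to get the second assertion. The last one holds because a $(2K,\delta_{t'})$-segment has $O_B(1/\delta_{t'})$ points. \qed

\subsection{Changing the direction}

From now on $n$ is large and $t\le n$. We cut the square of our type into {\em bands} in which $H_2$ varies by at most $\delta_n^6$, and we denote by $E'$ the part of $E$ in one band. For $H,H'\in E'$, the two heights of a class satisfy
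\begin{equation}\label{vary} h'(z)-h(z)=(H'_1-H_1)\big(\xi(z)+O(B)\big)+O\big(\delta_n^6(|m(z)|+B)\big). \end{equation}
By Lemmas \ref{per}(iii) and \ref{tele}, all the classes to which we apply this have $|m(z)|=O_B(\delta_n^{-4})$, so the last term is $o(\delta_n)$.

\begin{definition} $J_t(H)$ is the longest dyadic interval containing $H_1$ whose length is at most $\delta_t/8D_t$, and $\gamma(t)$ is its generation. We put $\gamma_*=\lceil6\log_2(1/\delta_n)\rceil$. \end{definition}

The sequence $\gamma(t)$ is strictly increasing. We have $\gamma_*\le7n\log_2L$, and $\gamma_*-\gamma(n)$ tends to infinity with $n$, uniformly in $H$, by Lemma \ref{per}(iii).

\begin{lemma}\label{stab} Let $H\in E'$ and $J=J_t(H)$.
\begin{itemize}
\item[(i)] Let $H'\in E'$ with $H'_1\in J$, and let $w$ have width at least $\delta_t$ for $H$, or at least $2\delta_t$ for $H'$. From one direction to the other, its width, and the positions relative to $\DD$ of the points $x_0-h(w_0\dots w_{j-1})$ for fixed $x_0$, change by at most $\delta_t/2$.
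\item[(ii)] $J$ determines $t$, and determines $D_t$ up to a factor two.
\item[(iii)] When $H$ ranges over the directions of $E'$ with $J_t(H)=J$, the classes of $(C,\delta_t)$-segments take a number of values bounded in terms of $C$. The vectors $v(u)$ of Lemma \ref{steps}(i) take a number of values bounded in terms of $L$ only.
\end{itemize}\end{lemma}
{\bf Proof}\\
The width of $w$ is the smallest of the right ends of the intervals $I_{w_j}+h(w_0\dots w_{j-1})$ minus the largest of their left ends. Thus, if all the subwords of $w$ have $|\xi|\le X$, the quantities in (i) change by at most $|H_1'-H_1|(X+D_*)+o(\delta_n)$. This proves (i) when $w$ has width at least $\delta_t$ for $H$. If it does not, take a shortest subword of width less than $\delta_t$ for $H$. The same estimate applies to it with $X=D_t$, so $w$ cannot have width $2\delta_t$ or more for $H'$.

If $J=J_{t'}(H')$ with $t'>t$, then (i) gives $D_{t'}(H')\ge D_t(H)$, and $J_{t'}(H')$ is shorter than $J$. This contradiction gives (ii).

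For (iii), cut $J$ into a bounded number of short pieces, and choose one of our directions $H^0$ over each piece where there is one. By Lemma \ref{seg}(i) and the estimate above, a $(C,\delta_t)$-segment for a direction over the same piece gives a $(2C,\delta_t)$-segment for $H^0$, with the same class. We conclude by Lemma \ref{seg}(ii). In the same way, the word $u$ of a jump has, for $H^0$, width at least $0.9\,\delta_{t+1}$ and $|h(u)|<\delta_{t+1}/9$, and Lemma \ref{per}(ii) applies. \qed

\section{Holes}

\subsection{Balanced pairs}

In this subsection $h$ and $\xi$ are arbitrary linear forms on $\R^3$, and $\sigma_1,\dots,\sigma_k$ are arbitrary signs.

\begin{definition} For $x\in\R^k$, the pair $(h,x)$ is {\em $C$-balanced} if, for every finite $\Phi\subset\Z^3$ and all $c<c'<c+1$ outside the sets $x_i+h(\Z^3)$,
$$\Big|\sum_i\sigma_i\,\#\{m\in\Phi : c<x_i+h(m)<c'\}\Big|\le C\,\#\{m\in\Phi : \dist(m,\Z^3\setminus\Phi)\le C,\ |h(m)-c|\le C\}.$$\end{definition}

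For fixed $C$, this is a closed condition on $(h,x)$. The next lemma reduces to Oren's theorem on step functions with bounded ergodic sums \cite{oren}, whose short proof we recall.

\begin{lemma}\label{oren} If $(h,x)$ is $C$-balanced and $h(\Z^3)$ has rank two, then in each coset of $h(\Z^3)$ the signs of the $x_i$ add up to zero. \end{lemma}
{\bf Proof}\\
After a change of basis and of $C$, $h(m)=am_1+bm_2$ with $a/b$ irrational. Take $\Phi=[r,r']\times[-R,R]\times[1,R]$, divide by $R$ and let $R$ tend to infinity. We find that the step function
$$\varphi(y)=\sum_i\sigma_i\,\#\{m_2\in\Z : c<x_i+y+bm_2<c'\}$$
on $\R/b\Z$ has bounded sums along the orbit of $0$ under the rotation by $a$. By doubling the orbits of its discontinuities, we make $\varphi$ continuous over a minimal system. By the Gottschalk--Hedlund theorem \cite{gh}, $\varphi(y)=\psi(y+a)-\psi(y)$ with $\psi$ continuous on this system. Modulo $1$, $\psi$ is invariant, hence constant; so $\psi$ is a step function. Therefore the jumps of $\varphi$ along each orbit add up to zero. This is the assertion, if we choose $c'-c$ outside the sets $x_i-x_j+h(\Z^3)$. \qed

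\begin{lemma}\label{line} Let $\pi=(h,\xi):\R^3\to\R^2$ have rank two, and let $P_i=(x_i,y_i)\in\R^2$ be such that the points $P_i+\pi(m)$, $1\le i\le k$, $m\in\Z^3$, are all distinct. Then every interval contains a $\tau$ for which $(h+\tau\xi,x+\tau y)$ is not $C$-balanced for any $C$. \end{lemma}
{\bf Proof}\\
Put $\Delta(m,m')=\det(\pi m,\pi m')$. As $\pi$ is injective on $\Z^3$, the kernel of $\Delta:\bigwedge^2\Q^3\to\R$ is either zero or $\bigwedge^2\Pi$ for a rational plane $\Pi$; in the first case we put $\Pi=\{0\}$. The vectors $m$ for which $\tau=-h(m)/\xi(m)$ is interior to our interval form a nonempty open cone. If $m$ is primitive, in this cone and not in $\Pi$, then $h+\tau\xi$ has kernel $\Z m$ on $\Z^3$. If the lemma fails, Lemma \ref{oren} shows that for all these $m$
\begin{equation}\label{pair} \mbox{in each coset of $\pi(\Z^3)+\R\,\pi m$, the signs of the $P_i$ add up to zero.} \end{equation}

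We claim that if $P\notin\pi(\Q^3)$, then for every large prime $q$ there is a nonzero residue class of vectors $m$ modulo $q$ for which $P\notin\pi(\Z^3)+\R\,\pi m$. Put $\Delta_P(m)=\det(\pi m,P)$, and let $\Omega\subset\R$ be the finitely generated group spanned by the values of $\Delta$ and $\Delta_P$ on integer vectors. If the claim fails for $q$, then in $\Omega/q\Omega$ we have $\Delta_P(m)\in\Delta(m,\Z^3)$ for all $m$. For large $q$, $\Delta$ has the same rank modulo $q$ as over $\Q$.
\begin{itemize}
\item If this rank is three, we see $\Delta_P$ as a linear map from ${\mathbb F}_q^3$ to $\bigwedge^2{\mathbb F}_q^3$ with $m\wedge\Delta_P(m)=0$. Its matrix is antisymmetric, so $\Delta_P=\Delta(\cdot,r)$ for some $r$.
\item If it is two, take a basis of $\Z^3$ with $e_1,e_2\in\Pi$. For $m$ in the span of $e_1,e_2$, $\Delta_P(m)$ is a multiple of $\Delta(m,e_3)$. As $\Delta(\cdot,e_3)$ is injective on this plane, the factor is a constant $\lambda$. Also $\Delta_P(e_3)=\Delta(e_3,r')$ with $r'$ in this plane. So $\Delta_P=\Delta(\cdot,r)$ with $r=\lambda e_3+r'$.
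\end{itemize}
If the linear system $\Delta_P=\Delta(\cdot,r)$ is solvable modulo infinitely many primes, it has a rational solution $r$, and then $P=\pi(r)$. This proves the claim.\\

Let $S$ be the set of $i$ such that $P_i-P_1=\pi(r_i)$ with $r_i\in\Q^3$, and let $q_0$ be a common denominator of the $r_i$. As the $r_i$ are distinct modulo $\Z^3$, there is $\chi\in\Z^3$ such that
\begin{equation}\label{fourier} \sum_{i\in S}\sigma_i\,{\bf e}(\chi\cdot r_i)\ne0, \end{equation}
where ${\bf e}$ is the standard character of $\R/\Z$. Let $m^0$ be a primitive vector orthogonal to $\chi$. We apply the claim to the $P_j-P_i$, $i\in S$, $j\notin S$, with distinct primes not dividing $q_0$. Primitive vectors in a given primitive residue class have positive density in every open cone. So we can choose a primitive $m\notin\Pi$ in our cone, in all these residue classes, and congruent to $m^0$ modulo $q_0$.

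For this $m$, no coset in \eqref{pair} contains both a $P_i$ with $i\in S$ and a $P_j$ with $j\notin S$. If $i,j\in S$ are in the same coset, then $r_i-r_j\in\Z^3+\Q m$ because $m\notin\Pi$. Hence $r_i-r_j\in\Z^3+q_0^{-1}\Z m$, and $\chi\cdot(r_i-r_j)$ is an integer. Thus \eqref{pair} contradicts \eqref{fourier}. \qed

\subsection{Holes and resonances}

\begin{proposition}\label{hole} For every $0<\varepsilon<1$ there are integers $N_\varepsilon$ and $\ell_1$, independent of $B$, such that for each $H\in E'$ and each active step $t<n$ at least one of the following holds:
\begin{itemize}
\item $t$ is {\em resonant}: there is a class $z\ne0$ with $\|z\|_t\le N_\varepsilon$ and $|z|_t\le\varepsilon\|z\|_t^{-2}$;
\item $J_t(H)$ has a {\em hole}: a dyadic subinterval of relative length $2^{-\ell_1}$ which contains $H'_1$ for no $H'\in E'$.
\end{itemize}\end{proposition}
{\bf Proof}\\
We use the frame of $H$ at step $t$, with $\delta=\delta_t$, $D=D_t$. For $H'\in E'$ with $H'_1\in J_t(H)$, put
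$$\bar h'(m)=h'\Big(\sum m_lb_l\Big)/\delta,\qquad x'_i=h'(q_i-q_1)/\delta.$$
We denote by $(\bar h,x)$ this pair for $H'=H$, and define $(\bar\xi,y)$ in the same way from $\xi/D$. By Proposition \ref{frame}(iii), $\bar h$, $x$, $\bar\xi$, $y$ are bounded, and a $2\times2$ minor of $(\bar h,\bar\xi)$ is bounded away from zero. By \eqref{vary},
\begin{equation}\label{affine} (\bar h',x')=(\bar h+\tau\bar\xi,\ x+\tau y)+O(B/D_*)+o(1),\qquad\tau=(H'_1-H_1)D/\delta. \end{equation}
The interval $J_t(H)$ corresponds to an interval $\Theta\subset[-1,1]$ of values of $\tau$, of length at least $1/16$.

Consider a graph $\Gamma_\Sigma$ for $H'$, with $|\Sigma|=8K\delta$. Its edges come from $4K\delta$-links for $H'$. We move such a link by $2K\delta$, as we did for \eqref{link}, and transfer it to $H$ by Lemma \ref{stab}(i). By Proposition \ref{frame}(i) we get an $(8K,\delta)$-segment for $H$. By Proposition \ref{frame}(iv), the ends of an edge are thus at bounded distance in the coordinates of the frame. We apply Lemma \ref{charge} to the set of the vertices $q_i+\sum m_lb_l$ with $m\in\Phi$, and find that $(\bar h',x')$ is $C$-balanced, with $C\lesssim1$.

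Now there is $N_\varepsilon$ such that no data $(\bar h,x,\bar\xi,y,\Theta,\sigma)$ with the above bounds have both of the following properties:
\begin{itemize}
\item $\max\big(|\bar h(m)+x_j-x_i|,|\bar\xi(m)+y_j-y_i|\big)\ge\varepsilon(1+|m|_\infty)^{-2}$ whenever $1+|m|_\infty\le N_\varepsilon$, unless $i=j$ and $m=0$;
\item for every $\tau\in\Theta$, $(\bar h+\tau\bar\xi,x+\tau y)$ is within $1/N_\varepsilon$ of a $C$-balanced pair.
\end{itemize}
Otherwise, a limit of such data would contradict Lemma \ref{line}. The first property holds if $t$ is not resonant. If $\ell_1$, $D_*/B$ and $n$ are large enough, \eqref{affine} shows that the second one holds when there is no hole. \qed

\section{Dimension}

\subsection{Thin sets}

We say that a set of directions in a band, depending on $n$, is {\em thin} if for large $n$ its projection on the first coordinate meets at most $2^{(1-\eta)\gamma_*}$ dyadic intervals of generation $\gamma_*$. Here $\eta>0$ depends only on $k$, and the estimate is uniform in the band. We denote by $J^i(s)$ the dyadic interval of generation $i$ containing $s$. The second part of the next lemma is the usual mean porosity estimate, see \cite{kr}.

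\begin{lemma}\label{thin} Let $\theta>0$ depend only on $k$. There is $\ell_0(\theta)$ such that a set $X\subset E'$ is thin in each of the following cases.
\begin{itemize}
\item[(i)] For each dyadic interval $J$ and each $\ell\ge\ell_0$, at most $2^{9\ell/10}$ dyadic subintervals of relative length $2^{-\ell}$ are declared {\em special for $J$}. Each $H\in X$ has a family of pairs $(i,\ell)$, with $\ell\ge\ell_0$, $i+\ell\le\gamma_*$ and $J^{i+\ell}(H_1)$ special for $J^i(H_1)$, such that the intervals $[i,i+3\ell)$ cover at least $\theta\gamma_*$ integers.
\item[(ii)] For each $H\in X$, the interval $J^i(H_1)$ has a hole for at least $\theta\gamma_*$ values of $i\le\gamma_*-\ell_1$.
\end{itemize}\end{lemma}
{\bf Proof}\\
(i) By choosing the longest ones first, we extract disjoint intervals $[i,i+\ell)$ of total length at least $\theta\gamma_*/5$. For a given family of such intervals, the points which satisfy the conditions fill at most $2^{(1-\theta/50)\gamma_*}$ intervals of generation $\gamma_*$. A family has at most $\gamma_*/\ell_0$ members, so there are at most $2^{\theta\gamma_*/100}$ families if $\ell_0$ is large.

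(ii) After cutting $X$ into $\ell_1$ parts, we may suppose that $\theta\gamma_*/\ell_1$ of the values of $i$ are in a fixed class modulo $\ell_1$. Along the generations of this class, distribute a unit mass by sharing the mass of each interval equally among those of its descendants which meet the projection of $X$. Each final interval gets a mass at least $2^{-\gamma_*}(1-2^{-\ell_1})^{-\theta\gamma_*/\ell_1}$. \qed

\begin{proposition}\label{jump} If $A_0$ is large enough in terms of $L$, the set $X_1$ of the $H\in E'$ such that $\sum\{g_t : t<n,\ t\mbox{ is a jump}\}>n/100$ is thin. \end{proposition}
{\bf Proof}\\
At a jump, let $J=J_t(H)$ and $\ell=\lfloor\log_2(D_{t+1}/D_t)\rfloor$. Fix a value $H_2^0$ of the second coordinate in the band. By Lemma \ref{steps}(i), $H_1$ is within $7\delta_t/D_{t+1}=O(2^{-\ell}|J|)$ of the solution $s$ of $(s,H^0_2,1)\cdot v(u)=0$. By Lemma \ref{stab}, for given $J$ and $\ell$ this confines $H_1$ to a number of subintervals of relative length $2^{-\ell}$ which is bounded in terms of $L$. We declare them special. The intervals $[\gamma(t),\gamma(t)+\ell)$ are disjoint, and their total length is at least $\frac n{200}\log_2L\ge\gamma_*/1400$. As $\ell\ge\log_2A_0-1$, Lemma \ref{thin}(i) applies. \qed\\

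This argument uses none of the parameters chosen after $A_0$. It fixes $A_0$, hence also $A_1$, $l_1$, $l_2$ and $K$.

\subsection{Resonances are rare}

For $i\le j$, we write $Q=\delta_i/\delta_j=L^{j-i}$ and $P=D_j/D_i$, and we let $G$ be the product of the $D_{t+1}/D_t$ over the steps $i\le t<j$ which are not active.

\begin{definition} An active step $j$ is {\em good} if $G^3Q^{1/5}\le A_0P$ for every $i\le j$. \end{definition}

The next lemma is an instance of the argument of Pliss \cite{pli}.

\begin{lemma}\label{good} There is $\theta_0>0$, depending only on $k$, such that every $H\in E'\setminus X_1$ with $D_n\ge L^{2n/5}D_0$ has at least $2\theta_0n$ good steps $j<n$. \end{lemma}
{\bf Proof}\\
Put $\varphi_t=g_t-\frac15$ if $t$ is active, and $\varphi_t=-2g_t-\frac15$ otherwise. By \eqref{lazy}, $\sum_{t<n}\varphi_t\ge(\frac25-\frac15-\frac{12}{100})n=\frac{2n}{25}$, while $\varphi_t\le\log_LA_0$. So the partial sums reach a new maximum at least $2n/(25\log_LA_0)$ times. At such a step $j$ we have $\varphi_i+\dots+\varphi_j\ge0$ for all $i\le j$. Thus $j$ is active and good. \qed

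\begin{proposition}\label{reso} If $\varepsilon$ is small enough in terms of $k$, the set $X_2$ of the $H\in E'$ which have at least $\theta_0n$ good resonant steps $j<n$ is thin. \end{proposition}
{\bf Proof}\\
In this proof, the constants in $\lesssim$ do not depend on $\varepsilon$. Let $j$ be good and resonant, with class $z$; we write $\|z\|$ for $\|z\|_j$. The idea is to go back to the scale at which $\xi(z)$ was not yet small, and to show that at this scale there were few possibilities for $z$.

Let $i\le j$, with the corresponding $P$, $Q$, $G$. For consecutive active steps $t<t'$ in $[i,j]$ we have $D_{t'}\le A_0GD_t$. If $|\xi(z)|\le D_{t'}$, then $|z|_{t'}\le1$, and Lemma \ref{tele} gives
$$|\alpha_t(z)-\alpha_{t'}(z)|\lesssim\frac{G}{\delta_{t'}D_{t'}}\lesssim\frac G{\delta_jD_j}.$$
Also $|\alpha_j(z)|\lesssim\|z\|/\delta_jD_j$. So, if $t\in[i,j]$ is active and $|\xi(z)|\le D_{t'}$ for all active $t'\in(t,j]$,
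\begin{equation}\label{sum} |\alpha_t(z)|\lesssim\frac{\|z\|\,(j-i+1)\,G}{\delta_jD_j}. \end{equation}

Suppose first that $|\xi(z)|\le D_t$, where $t$ is the first active step, and take $i=0$. Then $D_t\le GD_0$, and $1/\delta_t\lesssim D_t/\delta_jD_j$. By \eqref{sum} and the last assertion of Lemma \ref{tele}, $m=m(z)$ satisfies
$$(1+|m_1|)(1+|m_2|)=O\big((j+1)G^2Q/P\big)=O\big((j+1)Q^{4/5}\big),$$
with constants independent of $H$, $j$ and $n$. But $|h(z)|\le\delta_0/Q$ with $Q=L^j$, and $\frac45\cdot\frac{11}{10}<1$. By \eqref{dio}, $j$ is bounded independently of $H$ and $n$. We discard these values of $j$.\\

Otherwise, let $i$ be the last active step with $D_i<|\xi(z)|$. We have $i<j$, as $|\xi(z)|\le D_j$. Put
$$\lambda=|\xi(z)|/D_i\in(1,A_0G],\qquad R=Q\|z\|^2/\varepsilon,\qquad\ell=\lfloor\log_2R\rfloor.$$
By \eqref{sum}, $|\nu_i(z)|\lesssim\|z\|(j-i)GQ/P$. As $P\lesssim Q$ by Lemma \ref{tele}, and $j$ is good,
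\begin{equation}\label{few} \lambda^2(1+|\nu_i(z)|)\lesssim\|z\|(j-i)\,Q^{4/5}\lesssim R^{5/6},\qquad\mbox{while}\quad|h(z)|\le\delta_i/R. \end{equation}

We now fix a dyadic interval $J$ and an integer $\ell$, and count the classes $z$ which arise in this way from some $H\in E'$ with $J_i(H)=J$. By Lemma \ref{stab} and Proposition \ref{frame}(ii), $J$ determines $i$, and leaves boundedly many possibilities for the function $\nu_i$. For each of them, fix a direction $H^0$ which produces it. By \eqref{vary}, our classes have $|z|_i\lesssim\lambda$ for $H^0$. By \eqref{count} and \eqref{few}, there are $\lesssim2^{5\ell/6}$ of them in each dyadic range of $\lambda$, hence $\lesssim\ell\,2^{5\ell/6}$ in all.

For each of these classes, $|\xi(z)|>D_i\ge D_*$. By \eqref{vary}, the inequality $|h(z)|\le\delta_i/R$ confines $H_1$ to a set of diameter $\lesssim2^{-\ell}|J|$; the error $o(\delta_n)$ is harmless, since $\delta_i/R\ge\varepsilon\delta_n/N_\varepsilon^2$. We declare special the subintervals of $J$ of relative length $2^{-\ell}$ which meet one of these sets. As $\ell\ge\log_2(1/\varepsilon)-1$, there are at most $2^{9\ell/10}$ of them if $\varepsilon$ is small.

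Finally $\gamma(j)-\gamma(i)\le\log_2(PQ)+1<3\ell$ for small $\varepsilon$, and $\gamma(i)+\ell\le\gamma(j)+\log_2(2N_\varepsilon^2/\varepsilon)\le\gamma_*$ for large $n$. For $H\in X_2$, the intervals $[\gamma(i),\gamma(i)+3\ell)$ thus cover at least $\theta_0n/2$ of the integers $\gamma(j)$. Lemma \ref{thin}(i) applies with $\theta=\theta_0/(14\log_2L)$, once $\varepsilon$ is so small that $\ell\ge\ell_0(\theta)$. \qed

\subsection{End of the proofs}

{\bf Proof of Theorem \ref{box}}\\
Let $H\in E$ and $r=\lfloor1/(Bd\delta_n)\rfloor$. At most $dr$ words of length $r$ have positive width, so one of them has width at least $\delta_n$. The vectors $v(w)$ of its $r$ prefixes are distinct, as $T$ has no periodic point, and they satisfy $|H\cdot v(w)|\le B$. So the first or the second coordinate of one of them is, in absolute value, at least a constant, depending on $B$, times $\delta_n^{-1/2}$. The two coordinates play symmetric roles, and $D_0\le\delta_0^{-4}$. Hence it is enough to cover, for large $n$, the directions of $E$ such that $D_n\ge L^{2n/5}D_0$.

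In a given band, those which are in $X_1$ or $X_2$ form a thin set by Propositions \ref{jump} and \ref{reso}. By Lemma \ref{good}, the others have at least $\theta_0n$ active steps which are not resonant. They form a thin set by Proposition \ref{hole} and Lemma \ref{thin}(ii). There are $O(2^{\gamma_*})$ bands, so $E$ is covered by $O(2^{(2-\eta)\gamma_*})$ squares of side $2^{-\gamma_*}$, where $\eta>0$ depends only on $k$. As $\gamma_*$ increases with $n$ by bounded gaps, the theorem follows. \qed\\

By Section \ref{stype}, Theorem \ref{main} and Corollary \ref{c1} are now proved. For Corollary \ref{c2} we need Dynnikov's principle that chaos occurs on a single level \cite{dyn}. As it is usually stated for generic functions, we derive what we need from Lemma \ref{wall}.\\

{\bf Proof of Corollary \ref{c2}}\\
By Theorem \ref{main}, it is enough to treat a level $c\ne0$ and a direction $H$ with rationally independent coordinates. Let $Z$ be an unbounded curve in a plane section of the level $c$. By symmetry, a parallel section of the level $-c$ contains an unbounded curve $Z'$. Let $\rho>0$. By compactness of the torus, there are $y\in Z'$ and infinitely many $f\in\Z^3$ such that $Z'$ comes within $\rho$ of $y+f$. These vectors have $|H\cdot f|\le2\rho$, so two of them, $f$ and $f'$, are independent. They define a wall $W$ whose curve $Y$ stays within $\rho$ of $Z'$.

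If $Z$ met some $Y^*+m$, then $\pr Z$, being unbounded, would meet $\pr(Y+m)$. The levels $c$ and $-c$ would then be at distance $O(\rho)$, which is false for small $\rho$. So $Z$ avoids all the integer translates of $W$. By Lemma \ref{wall}, $\det(f,f',\cdot)$ is bounded on $Z$, and $Z$ lies in a strip. \qed\\

The proof gives no numerical value for $\eta(g)$, because Proposition \ref{hole} uses compactness; we do not know whether $\eta$ can be taken independent of the genus. We have not treated polyhedral surfaces, nor the union over all the levels of an arbitrary function without symmetry. In both situations, saddles of opposite signs may keep the same height on an open set of directions. Lemma \ref{charge} may then give no information, and another source of holes would be needed.

\end{document}
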